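\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\sz}{\mathsf z}
\newcommand{\spp}{\mathsf p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Generic blow-up for incompressible Euler]{Generic finite-time blow-up for rotationally symmetric Euler flows below the $C^{1,1/3}$ threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

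\begin{abstract}
For every $\alpha\in(0,1/3)$, we prove that an open and dense set of decaying, finite-energy, axisymmetric swirl-free $C^{1,\alpha}$ velocities on $\R^3$ leads to finite-time blow-up of the incompressible Euler equations. The topology is the unweighted one of $C^{1,\alpha}\cap L^2$, no parity or sign is imposed, and the range of $\alpha$ is sharp. For small $\alpha$ we remove axisymmetry: blow-up holds on an open and dense set of velocities that are only invariant under one rotation of order at least three. The proofs follow a front that moves through the spatial scales, and use neither a self-similar profile nor spectral information.
\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{euler}
\partial_tu+u\cdot\nabla u+\nabla\mathsf P=0,\qquad \operatorname{div}u=0,\qquad u|_{t=0}=u_0
\end{equation}
on $\R^3$. By the theory of Lichtenstein and G\"unther, a datum in $C^{1,\alpha}\cap L^2$, $0<\alpha<1$, has a unique solution in that class on a maximal interval $[0,T_*)$. If $T_*<\infty$, the vorticity $\omega=\curl u$ satisfies $\int_0^{T_*}\|\omega\|_{L^\infty}dt=\infty$ \cite{BKM,Chemin}. We then say that $u_0$ \emph{blows up}.

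Such data are now known to exist, even among smooth fields \cite{OAI,ABC,SWZ2}. This paper asks whether they are exceptional or typical.

\subsection{Euler flows with a rotational symmetry}
Write $q=(q_h,z)\in\R^2\times\R$ and $r=|q_h|$. A closed subgroup $\cG\subset O(2)$ acts on $q_h$, and the symmetry $u(Qq)=Qu(q)$, $Q\in\cG$, is preserved by \eqref{euler}. The group $SO(2)$ gives the axisymmetric flows, and $O(2)$ gives those without swirl. A finite group does not reduce the dimension of the problem.

Swirl-free data with compactly supported vorticity are global if $\alpha>1/3$ by Danchin \cite{Danchin}, and if $\alpha=1/3$ by Shao, Wei and Zhang \cite{SWZ1}. Elgindi \cite{Elgindi} found swirl-free singularities for small $\alpha$. Elgindi, Ghoul and Masmoudi \cite{EGM} proved them stable in weighted spaces of axisymmetric perturbations, and C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} gave a multiscale construction.

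The whole range $\alpha<1/3$ was reached in 2026. Chen \cite{Chen} and Shao, Wei, Zhang and Zhang \cite{SWZZ} constructed self-similar profiles that are stable up to finitely many directions. Shkoller \cite{Shkoller} obtained singularities that persist under perturbations of the angular profile in a weighted H\"older topology. Bang and Cheskidov \cite{BC} found one datum that works for all $\alpha<1/3$. In these four results the vorticity is odd in $z$, and none gives a $C^{1,\alpha}$ neighborhood of singular data. Drivas and Elgindi \cite{DE} raised the further question of stability under three-dimensional perturbations.

\subsection{Main results}
Let $\cX^\alpha_\cG$ be the closure in $C^{1,\alpha}\cap L^2$ of the compactly supported, divergence-free, $\cG$-symmetric $C^{1,\alpha}$ fields.

\begin{theorem}\label{thm1}
For every $\alpha\in(0,1/3)$, the data that blow up contain an open and dense subset of the swirl-free space $\cX^\alpha_{O(2)}$.
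\end{theorem}

By \cite{Danchin,SWZ1}, the conclusion fails for every $\alpha\in[1/3,1)$. Our second result concerns three-dimensional flows.

\begin{theorem}\label{thm2}
There is $\alpha_0>0$ with the following property. Let $\alpha\in(0,\alpha_0)$, and let $\cG$ contain a rotation through an angle not in $\pi\mathbb Z$. Then the data that blow up contain an open and dense subset of $\cX^\alpha_\cG$.
\end{theorem}

The smallest admissible group is $\mathbb Z_3$. We call the settings of these theorems Case~I and Case~II. Both theorems come from a more precise statement.

\begin{theorem}\label{thm3}
In either case there is $\bar u\in\cX^\alpha_{O(2)}\cap C^\infty(\R^3\setminus\{0\})$ with the following property. Let $v_0\in\cX^\alpha_\cG$ have a global solution, for instance $v_0=0$, and let $\gamma>0$. If $L$ is large and $h$ is small in $\cX^\alpha_\cG$, then
\[u_0=v_0+\gamma\,\bar u(\cdot-Le_3)+h\]
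blows up. Moreover $\|\omega(t)\|_{L^\infty}\asymp(T_*-t)^{-1}$ as $t\uparrow T_*$, and $\omega$ stays bounded away from one trajectory on the axis.
\end{theorem}

\begin{remark}
These results have three limitations.
\begin{enumerate}
\item Smooth fields are not dense in $\cX^\alpha_\cG$, so we say nothing about generic smooth data.
\item Outside the swirl-free class we treat only small $\alpha$.
\item We do not remove symmetry altogether. It is used to make the horizontal vorticity vanish on the axis and to make the strain there axisymmetric.
\end{enumerate}
\end{remark}

The proofs borrow several ideas. Vorticity spread over many scales induces an almost linear velocity, as in Kiselev--\v Sver\'ak \cite{KS} and \cite{Elgindi}. The relative vorticity $(r^2|z|)^{-1/3}$ in Case~I is the limiting form of the weight in \cite{SWZZ}. Data concentrated near the axis, and the large self-deformation near $\alpha=1/3$, appear in \cite{BC}. Symmetry of order at least three was exploited by Elgindi and Jeong \cite{EJ}. Lemma~\ref{layers} is a variant of the estimates for striated vorticity \cite{Chemin} and layered media \cite{LV}. Placing a perturbation far from a given flow is familiar from \cite{BL}.

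\subsection{Organization of the paper}
Section~\ref{sec2} reduces the theorems to a local statement. Sections~\ref{sec3} and~\ref{sec4} prove it in Cases~I and~II, independently of each other. Appendix~\ref{app} contains two estimates for the Biot--Savart law.

\section{A road-map of the proof}\label{sec2}

\subsection{A local blow-up statement}
Let $\BS=\curl(-\Delta)^{-1}$. An \emph{admissible pair} on $[0,T]$ consists of
\begin{itemize}
\item a divergence-free $\cG$-symmetric field $u\in C_tC^1_b\cap L^\infty_tC^{1,\alpha}$ with $u(t,0)=0$, and
\item a field $\Omega_0\in C^\alpha_c$ that is the curl of a $\cG$-symmetric field.
\end{itemize}
If $X$ is the flow of $u$, we set
\[\Omega(t,X(t,a))=\nabla X(t,a)\,\Omega_0(a),\qquad U=\BS[\Omega],\qquad E=u-U+U(t,0).\]
Thus $E$ is the part of the velocity not induced by $\Omega$. Given $R>0$, define
\begin{align*}
\text{Case I:}\quad&\cN[V]=|V^r|/r,&&\|E\|_*=\sup_{B_{100R}}\big(|E^r|/r+|E|/|q|\big),\\
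\text{Case II:}\quad&\cN[V]=|\nabla V|,&&\|E\|_*=\|\nabla E\|_{C^\alpha(B_{100R})}.
\end{align*}

\begin{proposition}\label{prop}
In either case there are $R,C_0>0$, $\eps\in(0,1/2)$ and an axisymmetric azimuthal field $\bar\omega\in C^\alpha_c(B_{R/8})$, smooth outside the origin, with the following property. Suppose that an admissible pair satisfies
\[\supp\Omega_0\subset B_R,\qquad\|\Omega_0-\bar\omega\|_{C^\alpha}\le\eps,\qquad\sup_{[0,T]}\|E\|_*\le\eps.\]
Then on $[0,T]$:
\begin{enumerate}
\item[(a)] There is a function $\Phi$ with $\Phi(0)=1$ such that $\dot\Phi/\Phi^2$ and $\|\Omega\|_{L^\infty}/\Phi$ lie in $[C_0^{-1},C_0]$. In particular $T<C_0$.
\item[(b)] We have $|\Omega|\le C_0|q|^{-1/2}$ everywhere, $\cN[U]\le C_0$ outside $B_{R/8}$, and $|X(t,a)-a|\le R/20$ for $|a|\le R$.
\end{enumerate}
\end{proposition}

\subsection{The mechanism}
The field $\bar\omega$ lies in a cusp around the axis. A part of it at depth $y$ produces strain at the origin once it has been stretched by a prescribed amount. Let $f(t)$ be the depth that matches the stretching at the origin. We show that the parts near the front $y=f$ drive it at a rate exponential in $f$. This bounds the remaining time, and hence the further stretching behind the front. Only upper and lower bounds are needed, so there are no unstable modes to correct.

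In Case~I the self-deformation is not small. We compute it to leading order, and control the flattened vorticity only through its distribution function. In Case~II the self-deformation is small, but there is no transported scalar. Instead we propagate regularity along the material surfaces that were initially horizontal.

\subsection{Proof of the main theorems}
\begin{proof}[Proof of Theorem \ref{thm3}]
Put $\bar u=\BS[\bar\omega]$. Cutting off its vector potential shows that $\bar u\in\cX^\alpha_{O(2)}$. By scaling time we may take $\gamma=1$. Let $v$ be the solution with datum $v_0$. Take $L_k\to\infty$ and $h_k\to0$, and let $u_k$ be the corresponding solutions, with lifespans $T_k$. It suffices to prove the assertions for large $k$.

In the frame of the particle that starts at $L_ke_3$, the field $u_k$ forms an admissible pair with
\[\Omega_{0,k}=\bar\omega+\curl\big(\zeta\,(v_0+h_k)(\cdot+L_ke_3)\big).\]
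Here $\zeta\in C_c^\infty(B_R)$ is radial and equals $1$ on $B_{3R/4}$. Then $\Omega_{0,k}\to\bar\omega$ in $C^\alpha$. Balls and labels below refer to this frame. Let $t_k$ be the supremum of the times $t<\min(T_k,C_0)$ such that on $[0,t]$
\begin{equation}\label{glue}
\|E_k\|_*\le\eps,\qquad\cN[u_k]\le\sup_{[0,C_0]\times\R^3}\cN[v]+C_0+1\quad\text{outside }B_{R/8}.
\end{equation}
These bounds hold strictly at $t=0$ for large $k$. By (b), particles with $|a|\ge R/4$ stay outside $B_{R/8}$ until time $t_k$.

\emph{Step 1: uniform regularity outside $B_{R/2}$.}
In Case~I, the transport of $\omega^\theta/r$ gives $|\omega_k|\le C\min(1,r^\alpha)$ on these particles. By the energy bound and \eqref{five}, $u_k$ is bounded in $C^{1/2}$ and $u_k^r/r$ is equicontinuous outside $B_{R/2}$.

In Case~II, put $d(a)=\min(1,|a|-R/4)$ and
\[n(t)=\sup_{|a-a'|\le d(a)/2}d(a)^\alpha\,\frac{|\omega_k(X(a))-\omega_k(X(a'))|}{|a-a'|^\alpha}.\]
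By \eqref{glue}, the flow is uniformly bi-Lipschitz on balls of radius $c\,d(a)$. Interior Schauder estimates bound the same seminorm of $\nabla u_k\circ X$ by $C(1+n)$. The vorticity equation gives $n(t)\le C+C\int_0^tn$. Hence $u_k$ is bounded in $C^{1,\alpha}$ outside $B_{R/2}$, and $\nabla X$ is bounded in $C^\alpha$ there.

In both cases the sphere $|a|=R$ moves with bounded speed. So the center of the frame tends to infinity with $k$, uniformly in time.

\emph{Step 2: improvement of \eqref{glue}.}
The field $\omega_k-\Omega_k$ is carried by labels with $|a|\ge3R/4$. On bounded sets of the moving frame it tends to zero: after division by $r^\alpha$ in Case~I, and in $C^\alpha$ in Case~II. Since $u_k-U_k$ is bounded in $L^2$, its limits are harmonic and square integrable, hence zero. Thus $\|E_k\|_*\to0$, and $\cN[u_k-U_k]\to0$ on bounded sets of that frame, uniformly for $t<t_k$.

The same argument gives $\cN[u_k]\to0$ along points whose distances to the moving center and to the fixed origin both diverge.

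Near the fixed origin, subsequences of $u_k$ converge locally uniformly to a bounded, finite-energy, $C^{1/2}$ solution with datum $v_0$. It conserves energy \cite{CET}, so it equals $v$ by weak--strong uniqueness. By Step~1, $\cN[u_k]\to\cN[v]$ there.

\emph{Step 3: conclusion.}
For large $k$, \eqref{glue} holds with a fixed margin. If $t_k<T_k$, it persists beyond $t_k$. Indeed, $\nabla u_k$ and $\nabla U_k$ are continuous in time, and the local H\"older norms of the transported field $\omega_k-\Omega_k$ cannot jump upward. Therefore $t_k=\min(T_k,C_0)$, and (a) forces $T_k\le C_0$.

Since $\omega_k-\Omega_k$ is bounded, the Beale--Kato--Majda criterion gives $\Phi\to\infty$. Integrating (a) gives $\Phi\asymp(T_k-t)^{-1}$. The last assertion follows from (b).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Let $\mathcal O$ be the interior of the set of data that blow up. A nonempty open set either lies in $\mathcal O$ or contains a global datum $v_0$. In the second case it meets $\mathcal O$, by Theorem~\ref{thm3} with $\gamma$ small.
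\end{proof}

\subsection{Notation}
We fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The mean over $\{\rho\le|q|\le2\rho\}$ is $\langle\cdot\rangle_\rho$. We put $s_+=\max(s,0)$, $\kappa=|z|/r$ and $\mathsf D=\operatorname{diag}(1,1,-2)$. Other symbols are local to each section.

\section{Analysis of swirl-free flows}\label{sec3}

Fix $\alpha\in(0,1/3)$. We choose large constants $K,K_1,M,N$, in this order. Constants $C_\alpha$ depend only on $\alpha$, constants $C_K$ also on $K$, and $C,c$ also on $K_1$. None depends on $M$ or $N$. Set
\[\lambda=\frac{1-1/N}{\alpha}-3,\quad\delta=N^{-1/20},\quad y_*=10\log N,\quad R=e^{N^2},\quad\eps=e^{-N^3}.\]
Because $\alpha<1/3$, the number $\lambda$ has a positive limit as $N\to\infty$.

\subsection{The initial vorticity}
Write $\Omega=-g\,e_\theta$, so that $g/r$ is transported. To a label $a=(r_0,z_0)$ attach
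\[y=-\frac{\log|z_0|}{\lambda N},\qquad\tau=\frac1{3N}\log\frac{|z_0|}{r_0}.\]
Let $\phi(y,\tau)\in[0,1]$ be smooth, with $|\nabla\phi|\le CN$. We take $\phi=1$ on
\[\{y\ge-y_*,\ \max(y,-1)\le\tau\le y_++K\}\]
and $\phi=0$ at distance at least $1/N$ from this set. Define
\[g_*=\sgn(z)\,\kappa^{-1/3},\qquad\bar g=g_*\,e^y\phi,\qquad\bar\omega=-\bar g\,e_\theta.\]
On the support, for $y\ge0$, both $|\bar g|$ and $r_0^\alpha$ are comparable to $e^{-(N-1)y}$, with constants depending on $N$ and $K$. Thus $|\bar\omega|+r|\nabla\bar\omega|$ is bounded by a multiple of $r^\alpha$, and $\bar\omega\in C^\alpha_c(B_{R/8})$. It is smooth outside the origin.

Split $g=g^m+g^n$, where $g^m$ evolves from $\bar g$. Initially $|g^n|\le\eps r^\alpha$. As long as $z$ keeps its sign along a trajectory,
\begin{equation}\label{gm}
g^m=g_*\,\spp^{-1}e^y\phi(y,\tau),\qquad\spp:=\Big(\frac{r_0^2|z_0|}{r^2|z|}\Big)^{1/3}.
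\end{equation}

\subsection{The bootstrap assumptions}
The strain induced by the scales above $\rho$, and its density, are
\begin{equation}\label{Sdef}
S(\rho)=\frac3{8\pi}\int\big(1-\chi(|q|/\rho)\big)\frac{rz}{|q|^5}\,g\,dq,\qquad\sigma=-\rho\,\partial_\rho S.
\end{equation}
For $g=g_*$ the density is $c_*=\frac3{8\pi}\int_{\mathbb S^2}rz\,g_*>0$. Put $c_1=\lambda c_*/4$.

Define reference heights by $\dot\sz=-2S(\sz)\sz$ and $\sz(y,0)=e^{-\lambda Ny}$. Write
\[\sz=e^{-N(\lambda y+2x(y,t))},\qquad P=1+\tfrac2\lambda\partial_yx,\qquad f(t)=x(+\infty,t).\]
With $S$ and $\sigma$ evaluated at $\sz$, we have
\begin{equation}\label{ref}
\dot x=S/N,\qquad\dot P=2\sigma P,\qquad\partial_y\dot x=\lambda\sigma P.
\end{equation}
Let $Y(\rho,t)$ be the inverse of $y\mapsto\sz$. Let $t_y$ be the first time at which $f=y_+$, or $+\infty$ if there is none. Put
\[w(y,t)=e^{y-2(y-f)_+},\qquad\Pi(y,t)=1+\tfrac23c_*e^y(t-t_y)_+.\]
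At a radius $\rho$, or a point with $|q|=\rho$, the symbol $w$ means $w(Y(\rho,t),t)$.

We consider particles with $|a|\le R$. A particle is \emph{fresh} until the first time that $\kappa\le N^{-3/5}$, and \emph{spent} afterwards. Let $\cE(y,t)$ be the supremum of $|\log(P^{1/3}/\Pi)|$ and of $|\log(\spp/\Pi)|$ over the fresh particles of depth $y$.

We assume on $[0,\bar t]$, for all $y$ and $\rho$:
\begin{enumerate}
\item[(A1)] $\dot f\ge c_1e^f$, $\ \dot x\ge c_1w-N^{-9}$ and $|\dot x|\le Ke^{\min(y,f)}$.
\item[(A2)] $\frac12\le P\le K$ and $|x-\min(y,f)_+|\le K-1$. Moreover, $x\le f+\delta/4$ if $y\ge f$, and $x\ge y+N^{-1/4}$ if $y\le f-\delta$.
\item[(A3)] $|g|\le K_1w\kappa^{-\alpha}$ where $\kappa\ge1$, $\ \langle|g|\rangle_\rho\le K_1w$, and $\langle|g|^{5/2}\rangle_\rho^{2/5}\le W:=K_1N^{1/3}w$.
\item[(A4)] $\cE(y,t)\le M\delta\exp\big(M\int_0^tw(y,t')\,dt'\big)$.
\end{enumerate}
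We shall improve each of them by a margin. At $t=0$ the arguments below need no assumption. The improved bounds persist for a short time, because the flow of an admissible pair over a short interval is bi-Lipschitz close to the identity and $|g|/r^\alpha$ is bounded. Hence they hold on $[0,T]$.

We first record some consequences. Using $f$ as the variable of integration, (A1) gives
\begin{equation}\label{time}
\bar t-t\le\frac{e^{-f(t)}}{c_1},\qquad\int_0^{\bar t}w(y,t)\,dt\le C_\alpha,\qquad\int_0^{\bar t}w\,\mathbf 1_{\{|y-f|\le2\delta\}}\,dt\le C_\alpha\delta.
\end{equation}
It also gives $1\le\Pi\le C_\alpha$ and $|\partial_y\Pi|\le C_\alpha$. By (A4), $\cE=o(1)$ as $N\to\infty$.

By (A2), $|\rho\partial_\rho\log w|\le C/N$. By (A3), $|\sigma|\le Cw$, and so $|S(0)-S(\rho)|\le CNw$ when $Y\ge f$. Lemma~\ref{axi} applies and yields, in $B_{2R}$,
\begin{equation}\label{vel}
u^r/r=S+O(W+\eps),\qquad u^z=-2Sz+O\big((W+\eps)|q|\big).
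\end{equation}
In this ball $Y\ge-CN$ and $\rho e^Y\le C\rho^{1-1/(\lambda N)}$. Hence $|u|=o(R)$ there, and $|X-a|\le R/20$ for $|a|\le R$.

\subsection{Particle trajectories}
\begin{lemma}\label{traj}
Let $Y$ be evaluated at the current position of the particle.
\begin{enumerate}
\item[(i)] Spent particles stay in $\{\kappa\le2N^{-3/5}\}$. Over the time when a particle is fresh, $\int W(\kappa^{-\alpha}+\kappa^{-1})\,dt\le CN^{-1/15}$.
\item[(ii)] A fresh particle satisfies $Y=y+O(N^{-2/3})$ and, up to errors $O(N^{1/3})$,
\[\log|z|=\log\sz(y,t),\qquad\log(r/r_0)=Nx(y,t),\qquad\log\kappa=3N(\tau-x(y,t)).\]
\item[(iii)] A spent particle from $\supp\bar g$ satisfies $y\le f+\delta/2$ and $y-C_K\le Y\le y+CN^{-2/3}$.
\item[(iv)] Every particle satisfies $\log(r/r_0)\le N\min(Y,f)_++CN$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Where $\kappa\ge N^{-3/5}$ we have $W/\kappa\le K_1N^{14/15}w$. Thus \eqref{vel} and (A1) give
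\[\frac{d}{dt}\log\kappa\le-c_1Nw+CN^{-8}.\]
This proves the first claim. For the second, multiply by $\kappa^{-\alpha}+\kappa^{-1}$ and integrate, to get $N\int w(\kappa^{-\alpha}+\kappa^{-1})\,dt\le CN^{3/5}$.

(ii) Let $\Delta=\log|z|-\log\sz(y,t)$, and note that $\log(|q|/|z|)\le C\log N$. While $|\Delta|\le N$,
\[|\dot\Delta|\le Cw(y,t)(|\Delta|+\log N)+C(W+\eps)(1+\kappa^{-1}).\]
Gronwall's inequality, \eqref{time} and (i) give $|\Delta|\le CN^{1/3}$. Integrating the first formula in \eqref{vel} gives the remaining claims.

(iii) For a spent particle we may compute $Y$ at the radius $r$, with an error $O(1/N)$. Differentiating $r=\sz(Y,t)$ gives $\lambda NP\dot Y=-3S+O(W+\eps)$. Therefore
\[-C_Ke^{\min(Y,f)}\le\dot Y\le CN^{-9}.\]
Suppose that $Y\le f+1$ at a time $t'$. Then $\frac d{dt}e^{-Y}\le C_K$ and $\bar t-t'\le C_\alpha e^{-Y(t')}$. Consequently, for $t\ge t'$,
\begin{equation}\label{drift}
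-C_K\le Y(t)-Y(t')\le CN^{-9},\qquad\log\frac{r(t)}{r(t')}\le CN.
\end{equation}
On $\supp\bar g$ we have $\tau\ge\max(y,-1)-2/N$. If the particle is spent initially, then $\tau<0$. Hence $y\le2/N$ and $Y(0)=y+3\tau/\lambda\in[y-C_\alpha,y]$. If it becomes spent later, (ii) gives $y\le x(y,t)+CN^{-2/3}$ at that time, and (A2) implies $y\le f+\delta/2$. In both cases \eqref{drift} applies.

(iv) For fresh particles use (ii) and (A2). While a spent particle has $Y>f+1$, the difference $Y-f$ decreases at rate at least $\dot f/2$. On this part of the trajectory $\int w\,dt\le C$, so $\log r-Nf$ increases by at most $CN$. Afterwards use \eqref{drift}.
\end{proof}

\subsection{Bounds for the vorticity}
\begin{lemma}\label{vort}
We have $|g^n|\le N^{-20}w\,(r/|q|)^\alpha$. The part $g^s$ of $g^m$ carried by spent particles vanishes where $Y\ge f+\delta$, and
\[\langle|g^s|\rangle_\rho\le C_KN^{-1/15}w,\qquad\langle|g^s|^{5/2}\rangle^{2/5}_\rho\le C_KN^{1/3}w.\]
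On fresh particles, $|g^m|\le4w\kappa^{-1/3}$ if $Y\le f+\delta$, and $|g^m|\le N^{-20}w\kappa^{-\alpha}$ otherwise. In particular, (A3) is improved if $K_1$ is large.
\end{lemma}

\begin{proof}
A part of $g$ that is initially bounded by $Ar^\alpha$ is later bounded by $A(r/r_0)^{1-\alpha}r^\alpha$. Put $m=\min(Y,f)_+$. By Lemma~\ref{traj}(iv), (A2) and $1-3\alpha=\alpha\lambda+1/N$, this is at most
\begin{equation}\label{noise}
Ae^{CN}e^{m-\alpha\lambda N(Y-m)}(r/|q|)^\alpha\le Ae^{CN^2}w\,(r/|q|)^\alpha.
\end{equation}
Taking $A=\eps$ gives the bound for $g^n$.

On the shell of radius $\rho$, Lemma~\ref{traj}(iii) gives $|g^s|\le C_Kw\rho\,(r_0^2|z_0|)^{-1/3}$. It also confines $y$ to an interval of length $C_K$. The labels with $y$ in this interval and $r_0^2|z_0|\le s$ have volume at most $C_KNs$. Since the flow preserves volume, the part of the shell where $|g^s|>\Lambda w$ has measure at most $C_KN\Lambda^{-3}\rho^3$. This weak $L^3$ bound implies the $L^{5/2}$ bound. As $g^s$ lives on a fraction $C_\alpha N^{-3/5}$ of the shell, it also gives the $L^1$ bound, with $N^{1/3}N^{-2/5}=N^{-1/15}$.

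For fresh particles use \eqref{gm} and $\spp\ge1/2$. If $Y\ge f+\delta$ and $\phi\ne0$, Lemma~\ref{traj}(ii) and (A2) give $\log\kappa\ge N(Y-f)$. Hence $\kappa^{-1/3}\le\kappa^{-\alpha}e^{-(1/3-\alpha)N(Y-f)}$, which proves the last bound.
\end{proof}

\subsection{The self-deformation}
Let $\Xi_0$ be as in Lemma~\ref{axi}. We evaluate $\sigma$ at $\sz(y,t)$, and $\Xi_0$ at any $z$ with $|\log(|z|/\sz)|\le CN^{1/3}$. Put $\cE^*(y,t)=\sup_{|y'-y|\le N^{-1/3}}\cE(y',t)$.

\begin{lemma}\label{self}
We have $|\sigma|+|\Xi_0|\le C_\alpha w$ for all $y$, and $|\sigma|+|\Xi_0|\le CN^{-20}w$ for $y\ge f+2\delta$. If $1-y_*\le y\le f-2\delta$, then
\begin{equation}\label{behind}
\big|\sigma-c_*e^y/\Pi\big|+\big|\Xi_0+2c_*e^y/\Pi\big|\le Cw\,(\cE^*+\delta).
\end{equation}
Moreover, (A4) is improved if $M$ is large.
\end{lemma}

\begin{proof}
By \eqref{kernel}, the radii with $|\log(|q|/\sz)|\ge\sqrt N$ and the points with $\kappa\ge e^{\sqrt N}$ contribute $O(e^{-c\sqrt N}w)$ to both quantities. The first two claims now follow from Lemma~\ref{vort}.

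For \eqref{behind}, note that $g$ and $e^yg_*$ contribute $O(N^{-1/15}w)$ on the cone $\kappa\le2N^{-3/5}$. Every remaining point is occupied by a fresh particle. By Lemma~\ref{traj}(ii), its label satisfies
\[y'=y+O(N^{-1/2}),\qquad\tau=x(y',t)+O(N^{-1/2}).\]
Then $\phi=1$ by (A1) and (A2). Formula \eqref{gm} gives
\[g^m=g_*\,e^y\,\Pi^{-1}\big(1+O(\cE^*+N^{-1/2})\big).\]
Since $\sigma=c_*$ and $\Xi_0=-2c_*$ for $g_*$, we obtain \eqref{behind}.

For a fresh particle, \eqref{ref} and Lemma~\ref{axi} give
\begin{gather*}
\frac d{dt}\log\spp=-\frac13\Xi_0+O\big(W(\kappa^{-\alpha}+\kappa^{-1})+N\eps\big),\\
\frac d{dt}\log P^{1/3}=\frac23\sigma,\qquad\frac d{dt}\log\Pi=\frac{2c_*e^y}{3\Pi}\mathbf 1_{\{y<f\}}.
\end{gather*}
The band $|y-f|\le2\delta$ costs $C\delta$ by \eqref{time}, and $w\le CN^{-10}$ for $y\le1-y_*$. With Lemma~\ref{traj}(i) we find
\[\cE(y,t)\le C\delta+C\int_0^tw\,\cE^*\,dt'.\]
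For large $N$, (A4) gives $\cE^*\le2M\delta\exp(M\int_0^tw)$. Hence $\cE\le C\delta\exp(M\int_0^tw)$, and we choose $M\ge2C$.
\end{proof}

\subsection{Proof of Proposition \ref{prop} in Case I}
It remains to improve (A1) and (A2). By (A4), $P=\Pi^3(1+o(1))\in[3/4,C_\alpha]$. Lemma~\ref{self} gives $|\sigma P|\le C_\alpha w$ for all $y$, and $\sigma P\ge\frac34c_*e^y$ for $1-y_*\le y\le f-2\delta$. Integrate the last identity in \eqref{ref} from $y=-\infty$, using the smallness of $\sigma$ for $y\ge f+2\delta$. This yields
\begin{equation}\label{speed}
\dot x\ge2c_1e^{\min(y,f)}-CN^{-10},\qquad|\dot x|\le C_\alpha e^{\min(y,f)}.
\end{equation}
These bounds include $y=+\infty$, and they improve (A1) for large $K$.

For $y\ge f(t)$, the difference $f-x$ is the integral of $\lambda\sigma P$ over earlier times and larger depths. Apart from an error $O(N^{-20})$, only depths in $[y,y+2\delta]$ contribute. By \eqref{time}, $|x-f|\le C\delta^2$.

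After time $t_y$, \eqref{speed} and \eqref{time} show that $x$ changes by at most $C_\alpha$ and decreases by at most $CN^{-10}$. Thus $|x-\min(y,f)_+|\le C_\alpha$.

Finally, let $y\le f-\delta/2$. If $y\le-\delta/4$, then $x\ge-CN^{-10}\ge y+\delta/8$. Otherwise $\dot x\ge c\dot f$ while $f$ runs through $[y_+,y_++\delta/4]$, and so $x\ge y+c\delta$. This improves (A2) and closes the bootstrap.

Take $\Phi=e^f$. By \eqref{speed}, $\dot\Phi\asymp\Phi^2$. Estimate \eqref{noise}, applied to all of $g$, bounds $|g|$ by a fixed multiple of
\[w\le\min\big(e^f,\,C|q|^{-1/(\lambda N)}\big).\]
Also $\|g\|_{L^\infty}\ge ce^f$, by \eqref{behind} at $y=f-1$. The bound for $\cN[U]$ follows from Lemma~\ref{axi}, and the displacement was bounded after \eqref{vel}. \qed

\section{Analysis of flows with a discrete symmetry}\label{sec4}

We choose an absolute constant $\nu\in(0,1/4]$, then $K_0$ and $M$ large, and finally $\alpha$ small. Constants $C,c$ may depend on $\nu$ and $K_0$, and $C_M$ also on $M$. None depends on $\alpha$. Put $R=1$ and $\eps=\alpha^6$.

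Symmetry is used in the following way. On the axis, an invariant vector is vertical. An invariant traceless matrix has no entries mixing $q_h$ and $z$, and its symmetric part is a multiple of $\mathsf D$.

\subsection{The initial vorticity and the bootstrap assumptions}
Let $\beta=3\alpha/(1-\nu)$. Let $\psi\not\equiv0$ be smooth, odd, nonnegative on $(0,\infty)$ and supported in $\{1\le|s|\le2\}$. Define
\[\bar\omega=-\alpha\,r^\alpha\,\psi(z/r^{1-\beta})\,\chi(e^{1/\alpha}r)\,e_\theta.\]
Then $|\bar\omega|+r|\nabla\bar\omega|\le C\alpha r^\alpha$, so $\bar\omega$ has the required regularity. Also $|(\Omega_0-\bar\omega)_h|\le\eps r^\alpha$.

Put $\ell(a)=\max(|a_h|,|a_3|^{1/(1-\beta)})$. We consider labels with $\ell\le8$ and regard $\Omega$ as a function of the label. With $\eta=\alpha\log2/(1-\nu)$ and $j\ge-2$, set
\[l_j=2^{-j},\qquad y_j=j\eta,\qquad h_j=l_j^{1-\beta}=l_je^{3y_j},\qquad A_j=\{l_j/2\le\ell\le2l_j\}.\]
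The functions $\chi_j=\chi(2^j\ell)-\chi(2^{j+1}\ell)$, $j\ge0$, are supported in $A_j$ and sum to $1$ on $B_1\setminus\{0\}$.

Write $T[h]=\nabla\BS[h\circ X^{-1}]$. At a point $p$ of the axis outside $X(A_j)$, the symmetric part of $T[\chi_j\Omega]$ is $s_j(p)\mathsf D$, where
\begin{equation}\label{sj}
s_j(p)=\frac3{8\pi}\int\chi_j\,\frac{(X_3-p_3)\,(\Omega\times X)_3}{|X-p|^5}\,da.
\end{equation}
This involves only the horizontal part $\Omega_h$. Define $s_j=s_j(0)$ and
\begin{gather*}
S_j=\sum_{0\le i\le j}s_i,\qquad x_j=\int_0^tS_j,\qquad f=\lim_jx_j,\qquad m_j=\min(f,y_j),\\
v_j=e^{m_j}l_j^\alpha=e^{\nu y_j-(y_j-f)_+},\qquad w_j=1+v_je^{(y_j-f)_+/2}.
\end{gather*}

Call $a'$ a \emph{neighbor} of $a\in A_j$ if $a_3'=a_3$ and $s:=|a-a'|/l_j\le1/10$. Write $[h]=|h(a)-h(a')|$. Let $\theta_j(t)$ be the best constant, over all such pairs, in
\[[\nabla u\circ X]\le\theta_j\,v_j\,\mu(s),\qquad\mu(s)=s^{1/2}+\alpha s^\alpha.\]
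We assume on $[0,\bar t]$, for all $j$:
\begin{enumerate}
\item[(B1)] $\dot f\ge0$, $\ |x_j-m_j|\le K_0$, $\ \int_0^tw_j\le K_0$ and $|x_{j+1}-x_j|\le\alpha^{1/2}$. Moreover, $|x_j-f|\le1$ if $y_j\ge f+1/\nu$.
\item[(B2)] $\int_0^t|\nabla u\circ X-S_j\mathsf D|\le\alpha^{1/2}$ on $A_j$.
\item[(B3)] $I_j:=\int_0^t\theta_jw_j\le\exp\big(M\int_0^tw_j\big)$.
\end{enumerate}
For an admissible pair, $\dot f$ is continuous. The other quantities are Lipschitz in time, uniformly in $j$ and $a$. So it suffices to improve these bounds.

\subsection{Geometry of the flow}
By (B1) and (B2), the propagator of $\dot V=(\nabla u\circ X)V$ from $t'$ to $t$ is bounded by $Ce^{m_j(t)-m_j(t')}$ on $A_j$. Moreover,
\begin{equation}\label{tan}
\partial_iX=e^{x_j}\big(e_i+O(\alpha^{1/2})\big),\qquad i=1,2.
\end{equation}
On the axis, $\det\nabla X=1$ gives $\partial_3X_3=e^{-2x_j}(1+O(\alpha^{1/2}))$.

Put $L_j=e^{x_j}l_j$ and $H_j=e^{-2x_j}h_j$. Then $c\le H_j/L_j\le Ce^{3(y_j-f)_+}$. Integrate along the axis and then horizontally, using $|x_k-x_j|\le\alpha^{1/2}|k-j|$. On $A_j$ this gives
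\begin{equation}\label{pos}
X_h=e^{x_j}a_h+O(\alpha^{1/2}L_j),\qquad X_3=e^{-2x_j}a_3+O(\alpha^{1/2}H_j).
\end{equation}
The ratios $L_{j+1}/L_j$ and $H_{j+1}/H_j$ equal $\frac12+o(1)$ as $\alpha\to0$, and
\[0.4\le\max\big(|X_h|/L_j,\,|X_3|/H_j\big)\le2.1\qquad\text{on }A_j.\]

Let $p$ lie on the segment joining the images of $a\in A_j$ and a neighbor. If $|i-j|\ge4$, then $X(A_i)$ lies in the tube $\{r\le3L_i\}$, at distance at least $c\max(L_i,L_j)$ from $p$. So for $h$ supported in $A_i$ and $n=0,1$,
\begin{equation}\label{far}
|\nabla^nT[h](p)|\le C\|h\|_{L^\infty}\times
\begin{cases}L_i^{-n},&i\le j-4,\\ L_i^2L_j^{-2-n},&i\ge j+4.\end{cases}
\end{equation}
The first bound holds throughout the box $\{r\le3L_j,\ |z|\le3H_j\}$.

\subsection{Bounds for the vorticity}
Write $\Omega=\Omega^\parallel+\Omega^\perp$, where $\Omega^\parallel=\Omega_{0,h}\cdot\nabla_hX$ and $\Omega^\perp=\Omega_{0,3}\,\partial_3X$.

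\begin{lemma}\label{vort2}
On $A_j$, and for pairs of neighbors,
\begin{gather*}
[e^{-x_j}\nabla_hX]\le C\min(1,v_j)I_j\,\mu(s),\qquad|\Omega^\parallel|\le C\alpha v_j,\qquad[\Omega^\parallel]\le C\alpha v_j(1+I_j)\mu(s),\\
|\Omega^\perp_h|\le\alpha^4v_j,\qquad|\Omega^\perp|\le\alpha^4(1+v_j),\qquad[\Omega^\perp]\le\alpha^4v_js^\alpha.
\end{gather*}
\end{lemma}

\begin{proof}
For a column $V$ of $\nabla X$, Duhamel's formula gives
\begin{equation}\label{duh}
[V]\le Cv_j\,\mu(s)\int_0^t\theta_j\,|V(a')|\,dt'.
\end{equation}
For the first two columns $|V|\le Ce^{m_j}$. Since $v_j$ is nondecreasing in time and $v_j,1\le w_j$, the first bound follows. We also have $|\Omega_{0,h}|\le C\alpha l_j^\alpha$ and $[\Omega_{0,h}]\le C\alpha l_j^\alpha\mu(s)$. This gives the bounds for $\Omega^\parallel$.

Let $Z=\partial_3X$. From $\det\nabla X=1$ and \eqref{tan} we get $|Z_3|\le Ce^{-2m_j}+C\alpha^{1/2}|Z_h|$. The equation for $Z_h$ and (B2) then imply
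\[|Z_h|\le Ce^{m_j}\int_0^te^{-3m_j}\,|\partial_3u_h\circ X|\,dt'.\]
The times with $f\ge y_j$ contribute at most $Ce^{-3y_j}\le Cl_j^\alpha$ to the integral. At the other times, join $a$ to the axis horizontally, using a bounded number of neighbor steps in each $A_k$. Since $\partial_3u_h=0$ on the axis,
\[|\partial_3u_h\circ X|\le Ce^f\sum_{k\ge j-1}\theta_kl_k^\alpha.\]
These times therefore contribute at most $C_Ml_j^\alpha/\alpha$. Hence $|Z_h|\le C_Mv_j/\alpha$ and $|Z|\le C_M(1+v_j)/\alpha$. By \eqref{duh}, $[Z]\le C_Mv_j\mu(s)/\alpha$. Finally use $|\Omega_{0,3}|\le\alpha^6$ and $[\Omega_{0,3}]\le\alpha^6l_j^\alpha s^\alpha$.
\end{proof}

\subsection{Bounds for the velocity gradient}
\begin{lemma}\label{grad}
We have $|\nabla u\circ X-S_j\mathsf D|\le C_M\alpha w_j$ on $A_j$, and $\theta_j\le C(1+\max_{|i-j|\le4}I_i)$. Consequently (B2) and (B3) are improved.
\end{lemma}

\begin{proof}
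\emph{Step 1: a single shell.}
We apply Lemma~\ref{layers} to $\chi_i\Omega^\parallel$ and $\chi_i\Omega^\perp$. Measure $a_h$ in units of $l_i/100$ and $q$ in units of $L_i/100$, and rescale $a_3$ so that the flow preserves volume. The geometric hypotheses follow from \eqref{tan} and \eqref{pos}. For the monotonicity, note that $x_k\ge x_i-C$ when $k\ge i-1$.

Let $\bar I=1+\max_{|k-i|\le1}I_k$. By Lemma~\ref{vort2} we may take
\[(A,B)=C\bar I\,(\alpha v_i,\ \alpha^2v_i)\ \text{ for }\chi_i\Omega^\parallel,\qquad(A,B)=C\bar I\,\alpha^4(1+v_i,\ v_i)\ \text{ for }\chi_i\Omega^\perp.\]
Therefore $|T[\chi_i\Omega]|\le C_M\alpha(1+v_i)$. For neighbors in $A_j$ with $|i-j|\le3$, the oscillation of $T[\chi_i\Omega^\parallel]\circ X$ is at most $C\bar Iv_j\mu(s)$. The same holds for $\chi_i\Omega^\perp$ whenever $v_i\ge1$.

\emph{Step 2: the pointwise bound.}
The antisymmetric part of $\nabla U$ is $\frac12\Omega\times{}$, and $|\nabla E|\le\eps$. Both are acceptable. Note that $v_i\le e^{\eta|i-j|}v_j$.

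Let $p\in X(A_j)$ and $p^*=(0,p_3)$. By Step~1 and \eqref{far}, the shells $i\ge j-3$ contribute $O(C_M\alpha(1+v_j))$ to $\nabla U(p)$. Replacing $p$ by $p^*$ in the other shells costs the same. For those shells, \eqref{sj} and $|\Omega_h|\le C\alpha v_i$ give
\[\sum_{i\le j-4}|s_i(p^*)-s_i|\le C\alpha\sum_{i\le j-4}v_i\min(1,H_j/L_i)\le C\alpha v_j(H_j/L_j)^{1/6}\le C\alpha w_j.\]
Since $|s_i|\le C\alpha v_i$ for every $i$, the first claim follows.

\emph{Step 3: the oscillation.}
Let $j_0$ be the least $j\ge1$ with $v_j<1$. Then $v_{j_0}\asymp1$ and $y_{j_0}>f$. The pieces $\chi_i\Omega^\parallel$, and the pieces $\chi_i\Omega^\perp$ with $i<j_0$, are bounded by $C\alpha v_i$. Step~1 handles those with $|i-j|\le3$. By \eqref{far}, the others contribute $C\alpha v_js$. The field $\nabla E$ contributes $C\eps v_js^\alpha$.

It remains to treat $G=\sum_{i\ge j_0}\chi_i\Omega^\perp$, for which $|G|\le C\alpha^4$. If $j\le j_0-4$, use \eqref{far} again. Otherwise we apply Lemma~\ref{layers} once, in the units of the shell $j_0$. We have $|x_k-f|\le C$ for all $k\ge j_0-2$. By Lemma~\ref{vort2}, two points $b,b'$ of one horizontal plane in $\{\ell\le4l_{j_0}\}$ satisfy
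\begin{multline*}
|\Omega^\perp(b)-\Omega^\perp(b')|+\alpha^4e^{-f}|\nabla_hX(b)-\nabla_hX(b')|\\
\le C_M\alpha^3\big(|b-b'|/l_{j_0}\big)^\alpha.
\end{multline*}
This is immediate for neighbors. For other pairs $\ell(b)+\ell(b')\le C|b-b'|$, and we join both points to the axis as above. Thus we may take $A=C\alpha^4$ and $B=C_M\alpha^3$. We obtain
\[[T[G]\circ X]\le C_M\alpha^2\big(|a-a'|/l_{j_0}\big)^\alpha\le v_j\mu(s).\]
This proves the bound for $\theta_j$.

\emph{Step 4: the improvement.}
The first claim and (B1) improve (B2) for small $\alpha$. For $|i-j|\le4$ we have $\int w_i\le\int w_j+C\alpha$, so $I_i\le2\exp(M\int w_j)$. Hence
\[I_j\le C\int_0^tw_j\exp\Big(M\int_0^{t'}w_j\Big)dt'\le\frac CM\exp\Big(M\int_0^tw_j\Big).\]
We choose $M=2C$.
\end{proof}

\subsection{Proof of Proposition \ref{prop} in Case II}
Let $s_j^m$ be the part of $s_j$ that comes from $\bar\omega$. By Lemma~\ref{vort2}, $|s_j-s_j^m|\le\alpha\eta v_j$.

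On $A_j\cap\supp\bar\omega$ we have $|a_h|\asymp l_j$ and $|a_3|\asymp h_j$. By \eqref{tan} and \eqref{pos}, the integrand of $s_j^m$ in \eqref{sj} is nonnegative. For $y_j\ge2$ the integral is comparable to $\alpha l_j^{3+\alpha}h_j^2(L_j+H_j)^{-5}$. With $\varphi(s)=\min(e^{10s},e^{-5s})$, this reads
\begin{equation}\label{resp}
\Lambda^{-1}\mathbf 1_{\{y_j\ge2\}}\le\frac{s_j^m}{\eta\,e^{\nu y_j}\varphi(x_j-y_j)}\le\Lambda.
\end{equation}
Once $\alpha$ is small, $\Lambda\ge1$ is an absolute constant, independent of $\nu$, $K_0$ and $M$. We now fix $K=1/\nu=e^{31}\Lambda^2$.

The errors $\alpha\eta v_j$ are controlled by three consequences of (B1):
\begin{gather*}
\sum_i\eta v_i\le Ce^{\nu f},\qquad\sum_{i>j}\eta\int_0^tv_i\le C\ \text{ if }y_j\ge f(t),\\
\sum_{i\le j}\eta v_i\le Cw_j\ \text{ if }y_j\le f+K.
\end{gather*}
By the second of these and $s_i^m\ge0$, we have $x_j\le f+C\alpha$ when $y_j\ge f$.

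By the third, $x_j$ decreases by at most $C\alpha$ after $f$ has reached $y_j-K$. At that moment $x_j\ge y_j-K-1$, by (B1). If $y_j\le K$, use $t=0$ instead. Hence
\[x_j\ge y_j-K-2\qquad\text{whenever }y_j\le f+K.\]
Summing \eqref{resp} over $\max(f,2)\le y_j\le f+K$ gives
\begin{equation}\label{front}
\dot f\ge c_0e^{\nu f},\qquad c_0=\frac K{2\Lambda}e^{-10(K+2)}.
\end{equation}

For $y_j\ge f+K$, \eqref{resp} gives $\sum_{i>j}s_i^m\le\Lambda e^{10}e^{\nu y_j+10(f-y_j)}$. Integrating with \eqref{front}, we find
\[f-x_j\le\frac{\Lambda e^{10}}{c_0}\int_K^\infty e^{-(10-\nu)s}\,ds+C\alpha\le\frac{2e^{31}\Lambda^2}{9K}+C\alpha\le\frac12.\]
This improves the last condition in (B1).

After $f$ has reached $y_j$, at most $e^{-\nu y_j}/(c_0\nu)$ units of time remain. Meanwhile $S_j\le3\Lambda e^{\nu y_j}/\nu$. So $x_j\le y_j+1+3\Lambda/(c_0\nu^2)$. Next, \eqref{front} gives $\int w_j\le(4+2/\nu)/c_0$. These bounds do not involve $K_0$, and we choose $K_0$ large compared with them. Finally, $|x_{j+1}-x_j|\le C\alpha\int v_{j+1}\le C\alpha$. This closes the bootstrap.

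Take $\Phi=e^{\nu f}$. By \eqref{front} and $|s_j|\le C\alpha v_j$, we have $\dot\Phi\asymp\Phi^2$. Lemma~\ref{vort2} gives $|\Omega|\le Ce^{\nu m_j}$ on $A_j$. Since $|X|\le Ch_j$ there, this implies $|\Omega|\le C\min(\Phi,|q|^{-1/2})$. On a shell with $y_j$ close to $\max(f,2)$, we have $\max|\Omega|\ge c\alpha\Phi$.

If $y_j\le1/2$, then $x_j=O(\alpha)$, and \eqref{pos} gives $X-a=o(1)$. If $y_j\ge1/2$, both $X$ and $a$ are $o(1)$. Lemma~\ref{grad} bounds $\nabla U$ on $X(\{\ell\le8\})\setminus B_{1/8}$, and all other points outside $B_{1/8}$ are at distance at least $1$ from $\supp\Omega$. This proves (a) and (b). \qed

\appendix
\section{Two estimates for the Biot--Savart law}\label{app}

For $U=\BS[-g\,e_\theta]$ with $g$ axisymmetric, one has
\begin{equation}\label{five}
\big(\partial_r^2+\tfrac3r\partial_r+\partial_z^2\big)(U^r/r)=-\partial_z(g/r).
\end{equation}
This is a Poisson equation on $\R^5$. If $|g|\le r^\alpha$, then $|g|/r$ has integral at most $Cs^{4+\alpha}$ over any ball of radius $s$ in $\R^5$. Hence compactly supported $g$ of this size gives $U^r/r\in C^\alpha$.

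\begin{lemma}\label{axi}
Let $0<\alpha<1/3$ and let $-g\,e_\theta\in C_c^\alpha$. Let $W>0$ satisfy $|\rho\partial_\rho\log W|\le1/4$. Assume that $|g|\le W(|q|)\kappa^{-\alpha}$ where $\kappa\ge1$, and that $\langle|g|^{5/2}\rangle_\rho^{2/5}\le W(\rho)$ for all $\rho$. Put $V=U-U(0)$, and define $S$ by \eqref{Sdef}. Then, with $S$ and $W$ evaluated at $|q|$,
\[|V^r/r-S|+|V^z+2Sz|/|q|\le C_\alpha W.\]
Moreover, $\Xi=2V^r/r+V^z/z$ satisfies $|\Xi|\le C_\alpha W/\kappa$ for $\kappa\le1$, and $|\Xi-\Xi_0(z)|\le C_\alpha W\kappa^{-\alpha}$ for $\kappa\ge1$. Here $\Xi_0(z)=\int k_z(q')g(q')\,dq'$, where, with $p=(0,z)$,
\begin{equation}\label{kernel}
|k_z(q')|\le C\times\begin{cases}|z|^{-1}|q'|^{-2},&|q'|\le|z|/2,\\|q'-p|^{-3},&|z|/2\le|q'|\le2|z|,\\|z|\,|q'|^{-4},&|q'|\ge2|z|.\end{cases}
\end{equation}
Finally, $\int k_zg_*=-2c_*$.
\end{lemma}

\begin{proof}
By scaling take $|q|=1$, and split $g$ at the radii $1/4$ and $4$.

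The outer part induces a harmonic field on $B_2$ whose second derivatives are $O(W)$. Its gradient at $0$ is $(S+O(W))\mathsf D$. The inner part induces a field that is $O(W)$ at $0$, and $O(W)$ in $C^2$ near the unit sphere.

Consider the middle part. Its portion in $\{\kappa\ge1\}$ gives $U\in C^{1/2}$ and, by \eqref{five}, $U^r/r\in C^\alpha$, with norms $O(W)$. Its portion in $\{\kappa<1\}$ lies away from the axis. After integration in $\theta$, the kernel is bounded by $C$ over the distance in the meridian plane, and this is locally in $L^{5/3}$. So that portion induces a field of size $O(W)$. The field is also $O(W)$ in $C^2$ near $\{\kappa\ge2,\ |q|=1\}$.

This proves all the estimates for $V$ and $\Xi$, with $\Xi_0(z)=\Xi(0,z)$. Incompressibility gives $\Xi_0=-z\partial_z(V^z(0,z)/z)$. Also
\[U^z(0,z)=-\frac1{4\pi}\int\frac{r'g(q')}{|q'-p|^3}\,dq'.\]
Differentiation gives \eqref{kernel}.

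For $g=g_*\mathbf 1_{\{|q|<L\}}$, the quotient $V^z(0,z)/z$ depends only on $z/L$. Thus $\Xi_0=L\partial_L(V^z/z)$. This is the contribution of the sphere $|q|=L$, and it tends to $-2c_*$ as $L\to\infty$.
\end{proof}

The next estimate requires no quantitative regularity across the layers.

\begin{lemma}\label{layers}
Let $0<\alpha\le1/2$. Let $\Psi$ be a volume-preserving $C^{1,\alpha}$ diffeomorphism of $\R^3$, and let $g\in C^\alpha_c$. Denote by $\mathcal U$ the union of the horizontal discs of radius $2$ centered on $\supp g$. Suppose that, for $b,b'\in\mathcal U$ with $b_3=b_3'$,
\[|b_h|+|\Psi_h(b)|+|\nabla_h\Psi(b)|\le\Lambda,\qquad(\Psi_h(b)-\Psi_h(b'))\cdot(b_h-b_h')\ge|b-b'|^2/\Lambda.\]
Suppose also that $A\ge\|g\|_{L^\infty}$ and that, when moreover $|b-b'|\le1$,
\[|g(b)-g(b')|+\|g\|_{L^\infty}|\nabla_h\Psi(b)-\nabla_h\Psi(b')|\le\bar\mu(|b-b'|),\qquad\bar\mu(s):=As^{1/2}+Bs^\alpha.\]
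Then $H=\nabla^2\Delta^{-1}(g\circ\Psi^{-1})$ satisfies $|H|\le C_\Lambda(A+B/\alpha)$. For any $b,b'$ with $b_3=b_3'$,
\[|H(\Psi(b))-H(\Psi(b'))|\le C_\Lambda\big(As^{1/2}+Bs^\alpha/\alpha\big),\qquad s=|b-b'|+|\Psi(b)-\Psi(b')|.\]
\end{lemma}

\begin{proof}
For $c\in\R$, define the single-layer potential
\[\Gamma_c(p)=-\frac1{4\pi}\int_{\R^2}\frac{g(b_h,c)}{|p-\Psi(b_h,c)|}\,db_h.\]
Let $d=d(c,p)$ be the distance from $p$ to the image of the horizontal $1$-neighborhood of $\supp g\cap\{b_3=c\}$. Volume preservation gives
\begin{equation}\label{count}
|\{c:d(c,p)\le s\}|\le Cs\qquad(0<s\le1).
\end{equation}
Indeed, each such plane contains a disc of radius $s$ that is mapped into $B(p,(\Lambda+1)s)$.

We claim that, for $k=2,3$ and $0<d\le2$,
\begin{equation}\label{leaf}
|\nabla^k\Gamma_c(p)|\le C\bar\mu(d)\,d^{1-k}.
\end{equation}
If $p$ is at distance at least $1/\Lambda$ from the image of $\supp g\cap\{b_3=c\}$, the left side is $O(A)$ and the claim is clear. Otherwise, monotonicity and Brouwer's theorem give a point $b_0$ of the plane, within distance $1$ of that support, with $\Psi_h(b_0)=p_h$. Put $d_0=|p-\Psi(b_0)|\ge d$.

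Replace $g$ by $g(b_0)$, and $\Psi$ by its affine approximation at $b_0$. The resulting integral of the $k$-th derivative of the kernel over $\R^2$ is zero. For $\rho=|b-b_0|\le1$, every convex combination of $\Psi(b)$ and its affine approximation is at distance at least $(d_0+\rho)/C$ from $p$. The region $\rho>1$ contributes $O(A)$. Hence
\[|\nabla^k\Gamma_c(p)|\le CA+C\int_0^1\frac{\bar\mu(\rho)\,d\rho}{(d_0+\rho)^k}\le C\bar\mu(d_0)\,d_0^{1-k}.\]
Since $\bar\mu(d)d^{1-k}$ is decreasing, \eqref{leaf} follows.

The planes with $d\ge1/2$ together contribute $O(A)$ to $\int|\nabla^k\Gamma_c|\,dc$. This is because $\Psi(\supp g)$ lies in the tube $\{r\le\Lambda\}$.

Let $n$ be the unit normal of the layers. The jump relation for single-layer potentials gives
\[H=H_0+(g\circ\Psi^{-1})\,n\otimes n,\qquad H_0(p)=\int\nabla^2\Gamma_c(p)\,dc.\]
The second term satisfies both estimates by hypothesis. By \eqref{count} and \eqref{leaf},
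\[|H_0|\le CA+C\int_0^1\bar\mu(d)\,\frac{\mathrm dd}{d}\le C(A+B/\alpha).\]
For $|p-p'|\le s\le1/4$, use \eqref{leaf} with $k=2$ where $d\le2s$, and with $k=3$ along the segment elsewhere. This gives
\[|H_0(p)-H_0(p')|\le C\int_0^{3s}\frac{\bar\mu(\rho)}{\rho}\,d\rho+Cs\int_s^\infty\frac{\bar\mu(\rho)}{\rho^2}\,d\rho+CAs,\]
which is at most $C(As^{1/2}+Bs^\alpha/\alpha)$. For $s>1/4$, use the bound on $|H_0|$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772.
\bibitem{BC} J. Bang and A. Cheskidov, Sharp finite-time blow-up for unforced axisymmetric Euler without swirl via multiscale data, arXiv:2611.18151.
\bibitem{BKM} J. T. Beale, T. Kato and A. Majda, Remarks on the breakdown of smooth solutions for the 3-D Euler equations, Comm. Math. Phys. 94 (1984).
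\bibitem{BL} J. Bourgain and D. Li, Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces, Invent. Math. 201 (2015).
\bibitem{Chemin} J.-Y. Chemin, \emph{Perfect Incompressible Fluids}, Oxford University Press, 1998.
\bibitem{Chen} J. Chen, Asymptotically self-similar blowup for 3D incompressible Euler with $C^{1,1/3-}$ velocity I, II, arXiv:2605.15149, arXiv:2605.15130.
\bibitem{CET} P. Constantin, W. E and E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, Comm. Math. Phys. 165 (1994).
\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa and F. Zheng, Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$, Ann. PDE 11 (2025).
\bibitem{Danchin} R. Danchin, Axisymmetric incompressible flows with bounded vorticity, Russian Math. Surveys 62 (2007).
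\bibitem{DE} T. D. Drivas and T. M. Elgindi, Singularity formation in the incompressible Euler equation in finite and infinite time, EMS Surv. Math. Sci. 10 (2023).
\bibitem{Elgindi} T. M. Elgindi, Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$, Ann. of Math. 194 (2021).
\bibitem{EGM} T. M. Elgindi, T.-E. Ghoul and N. Masmoudi, On the stability of self-similar blow-up for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$, arXiv:1910.14071.
\bibitem{EJ} T. M. Elgindi and I.-J. Jeong, Symmetries and critical phenomena in fluids, Comm. Pure Appl. Math. 73 (2020).
\bibitem{KS} A. Kiselev and V. \v Sver\'ak, Small scale creation for solutions of the incompressible two-dimensional Euler equation, Ann. of Math. 180 (2014).
\bibitem{LV} Y. Y. Li and M. Vogelius, Gradient estimates for solutions to divergence form elliptic equations with discontinuous coefficients, Arch. Ration. Mech. Anal. 153 (2000).
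\bibitem{OAI} OpenAI, Finite time blowup for the Euler equation, preprint, 2026; see also F. Zheng, arXiv:2610.02509.
\bibitem{SWZZ} F. Shao, D. Wei, P. Zhang and Z. Zhang, Self-similar blow-up solutions of $d$-dimensional incompressible Euler equations with $C^{1,(1-2/d)-}$ velocity, arXiv:2605.19716.
\bibitem{SWZ1} F. Shao, D. Wei and Z. Zhang, Global regularity of axisymmetric Euler equations without swirl in higher dimensions, 2026.
\bibitem{SWZ2} F. Shao, D. Wei and Z. Zhang, Finite-time blow-up for axisymmetric Euler equations with swirl, arXiv:2612.10322.
\bibitem{Shkoller} S. Shkoller, Incompressible Euler blowup below the $C^{1,1/3}$ threshold, arXiv:2603.10945.
\end{thebibliography}

\end{document}
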